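\documentclass[a4paper]{article}

\title{Automorphism groups of free groups and \\ finite products of hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath, amssymb, amsthm}

\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bY}{{\bf Y}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcS}{\mathcal{S}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\IA}{IA}
\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\Ax}{Ax}

\newtheorem{bthm}{Theorem}
\newtheorem{bcor}[bthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\maketitle

\begin{abstract}
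\noindent We prove that for $n\geq 3$ no finite index subgroup of $\Out(F_n)$ or $\Aut(F_n)$ acts on a finite product of hyperbolic spaces with quasi-isometrically embedded orbits. The same holds for median-preserving actions on coarse median spaces of finite rank. Thus the Bestvina-Bromberg-Fujiwara embedding of mapping class groups has no analogue for these groups.

For $n\geq 4$ we also rule out every Masur-Minsky distance formula in which each cyclic subgroup has large projection to only finitely many spaces. We deduce that every action on a finite product of hyperbolic spaces is exponentially distorted, that no action on a finite product of quasi-trees is proper, and that these groups are not subgroups of any hierarchically hyperbolic group.
\end{abstract}

\section{Introduction}

Much of the study of $\Out(F_n)$ is guided by the analogy with mapping class groups of surfaces. For mapping class groups, the large scale geometry can be read from a family of hyperbolic spaces. Masur and Minsky proved that word length is comparable to a sum of distances in the curve complexes of subsurfaces \cite{MM00}. Bestvina, Bromberg and Fujiwara assembled these complexes into finitely many hyperbolic spaces, and so obtained an action on a finite product of hyperbolic spaces whose orbit maps are quasi-isometric embeddings \cite{BBF15}. We call such an action \emph{undistorted}. This action is the starting point of Hume's embedding of mapping class groups into finite products of trees \cite{Hu17}. Its factors may be taken to be quasi-trees \cite{BBF21}, and it underlies Petyt's theorem that mapping class groups are quasi-isometric to CAT(0) cube complexes \cite{Pe21}.

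There has been a sustained effort to build the same picture for $\Out(F_n)$; see the survey \cite{Be22}. The free factor and free splitting complexes are hyperbolic \cite{BF14a,HM13}. Using subfactor projections, Bestvina and Feighn constructed an action on a finite product of hyperbolic spaces in which every exponentially growing automorphism has positive translation length \cite{BF14b}. Qing and Rafi showed that quasi-geodesics can backtrack in subfactors, which obstructs the most natural distance formula \cite{QR18}. This leaves the question of whether a better choice of spaces would succeed. The exponential Dehn function of $\Out(F_n)$ \cite{BV12} does not decide it: the group $BS(1,2)$ also has exponential Dehn function, and its action on the product of the hyperbolic plane and a tree is undistorted.

The purpose of this paper is to show that no choice succeeds. Our first result holds for Bowditch's coarse median spaces of finite rank \cite{Bo13}. These include finite products of hyperbolic spaces, finite dimensional CAT(0) cube complexes and hierarchically hyperbolic spaces \cite{BHS19}. An isometric action \emph{preserves} a coarse median $\mu$ if $d(\gamma\mu(x,y,z),\mu(\gamma x,\gamma y,\gamma z))$ is bounded independently of $\gamma,x,y,z$.

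\begin{bthm}\label{median} Let $n\geq 3$ and let $\Gamma$ be a finite index subgroup of $\Out(F_n)$ or $\Aut(F_n)$. No isometric action of $\Gamma$ on a geodesic coarse median space of finite rank which preserves the median is undistorted. In particular, $\Gamma$ has no undistorted action on a finite product of hyperbolic spaces.
\end{bthm}

Actions on products are always assumed to permute the factors. The bound on $n$ is sharp. The group $\Out(F_2)$ is virtually free, and $\Aut(F_2)$ is commensurable with the mapping class group of the five-times punctured sphere \cite{DFG82}.

A distance formula might involve infinitely many hyperbolic spaces which cannot be assembled into finitely many. To treat this case we introduce \emph{projection systems} (Definition \ref{system}). These are invariant families $\set{d_Y}$ of uniformly Lipschitz hyperbolic pseudo-metrics on a group. We assume no Behrstock inequality, no nesting and no bound on complexity. We ask only that the system be \emph{tame}: each cyclic subgroup has large diameter in only finitely many $d_Y$. Subsurface projections are tame, and without some such condition every finitely generated group has a distance formula (Section \ref{examples}).

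Let $E\leq\Aut(F_3)$ be the subgroup generated by the inner automorphisms of $F_3=\langle a,b,c\rangle$ and the two automorphisms which fix $a,b$ and conjugate $c$ by $a$ or by $b$. By fixing the remaining basis elements we regard $E$ as a subgroup of $\Aut(F_n)$ for $n\geq3$ and of $\Out(F_n)$ for $n\geq 4$. We call a finitely generated subgroup of one of these groups \emph{ample} if it contains a finite index subgroup of $E$. All finite index subgroups are ample. So are the finite index subgroups of $\IA_n$ and of the group of basis-conjugating automorphisms, for $n\geq3$.

\begin{bthm}\label{formula} Let $\set{d_Y}_{Y\in\bY}$ be a tame projection system on an ample group $\Gamma$. There are elements $\gamma_m\in\Gamma$ and a constant $C$ such that, for every $m\geq 2$,
\begin{itemize}
\item the word length of $\gamma_m$ lies between $m/C$ and $Cm$,
\item $d_Y(1,\gamma_m)\leq C\log m$ for all $Y$,
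\item $d_Y(1,\gamma_m)\leq C$ for all but at most $C$ indices $Y$.
\end{itemize}
Hence the system does not satisfy a distance formula. If the system has no parabolics, then $d_Y(1,\gamma_m)\leq C$ for all $Y$ and $m$.
\end{bthm}

Applying this to finite systems we obtain the following.

\begin{bcor}\label{products} Let an ample group $\Gamma$ act on a finite product $X$ of hyperbolic spaces, and let $o\in X$. There is a sequence $\gamma_m\in\Gamma$ with $\abs{\gamma_m}\to\infty$ and $d(o,\gamma_m o)=O(\log\abs{\gamma_m})$. If the factors are quasi-trees, then the action is not metrically proper.
\end{bcor}

Every finitely generated group acts on a hyperbolic space with $d(o,\gamma o)$ comparable to $\log(1+\abs{\gamma})$. So the first assertion is optimal, and says that ample groups do no better than arbitrary groups.

\begin{bcor}\label{hhg} No ample group is isomorphic to a subgroup of a hierarchically hyperbolic group.
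\end{bcor}

The closest earlier results are these. Gersten used linear relations between commuting Nielsen automorphisms to show that $\Aut(F_3)$ is not CAT(0) \cite{Ge94}. Munro and Petyt showed that flats which branch in too many directions obstruct a space from being coarse median itself \cite{MP24}. The triangle in the proof of Theorem \ref{median} is in the spirit of both papers. The proof of Theorem \ref{formula} uses the diagonal in a product of two free groups. This idea comes from the proof by Formanek and Procesi that $\Aut(F_3)$ is not linear \cite{FP92}. Brendle and Hamidi-Tehrani showed that the Formanek-Procesi groups do not embed in mapping class groups \cite{BH01}, which is the forerunner of Corollary \ref{hhg}. Our lower bounds on word length use the method of Alibegovi\'c \cite{Al02}; compare also \cite{CP12}.

All our results concern actions or invariant structures. We do not decide whether $\Out(F_n)$ has a quasi-isometric embedding into a finite product of trees which ignores the group action, as in \cite{Hu17}. Theorem \ref{median} shows that such an embedding cannot be obtained from an undistorted action on a product of hyperbolic spaces. We also leave open whether the conclusion of Theorem \ref{formula} holds for $\Out(F_3)$.

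\subsection*{Plan of the paper}

Section \ref{systems} defines projection systems and gives examples. In Section \ref{construction} we construct two families of automorphisms and bound their word lengths from below. Section \ref{pfmedian} uses the first family to prove Theorem \ref{median}, and Section \ref{pfformula} uses the second to prove Theorem \ref{formula}. Corollaries \ref{products} and \ref{hhg} are proved in Section \ref{conseq}.

\section{Projection systems}\label{systems}

We call a pseudo-metric \emph{hyperbolic} if it satisfies Gromov's four point condition for some $\delta$. An isometry of a hyperbolic space is \emph{elliptic} if its orbits are bounded, \emph{loxodromic} if its orbits are quasi-geodesics, and \emph{parabolic} otherwise.

\begin{defn}\label{system} A \textbf{projection system} on a group $\Gamma$ consists of a $\Gamma$-set $\bY$ and a hyperbolic pseudo-metric $d_Y$ on $\Gamma$ for each $Y\in\bY$, such that
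\begin{enumerate}
\item $d_{\gamma Y}(\gamma x,\gamma y)=d_Y(x,y)$ for all $\gamma,x,y\in\Gamma$ and $Y\in\bY$,
\item $\norm{\gamma}:=\sup_Y d_Y(1,\gamma)$ is finite for each $\gamma\in\Gamma$.
\end{enumerate}
The system is \textbf{tame} if for each $\gamma\in\Gamma$ there is some $T$ such that $\langle\gamma\rangle$ has $d_Y$-diameter greater than $T$ for only finitely many $Y$.
\end{defn}

The stabiliser of $Y$ acts isometrically on $(\Gamma,d_Y)$ by left multiplication. The system \emph{has no parabolics} if none of these isometries is parabolic. When $\Gamma$ is finitely generated, the system \emph{satisfies a distance formula} if for every sufficiently large $K$ the sum
\[
\sum_{Y\,:\,d_Y(x,y)\geq K} d_Y(x,y)
\]
agrees with the word distance between $x$ and $y$ up to multiplicative and additive constants, which may depend on $K$.

The two axioms give
\begin{equation}\label{right}
d_Y(x,x\gamma)\leq\norm{\gamma}\qquad\text{for all } x,\gamma\in\Gamma \text{ and } Y\in\bY.
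\end{equation}
Let $B(\gamma)$ be the set of those $Y$ for which $\langle\gamma\rangle$ is $d_Y$-unbounded. By (\ref{right}), $B(\gamma^k)=B(\gamma)$ for $k\geq1$.

\begin{lem}\label{big} In a tame system, $B(\gamma)$ is finite and the $d_Y$-diameter of $\langle\gamma\rangle$ is bounded uniformly over $Y\notin B(\gamma)$. Every element commuting with $\gamma$ permutes $B(\gamma)$.
\end{lem}
\begin{proof} The first statement is immediate from tameness. If $\eta$ commutes with $\gamma$, then $d_{\eta Y}(\gamma^i,\gamma^j)=d_Y(\gamma^i\eta^{-1},\gamma^j\eta^{-1})$. By (\ref{right}) this differs from $d_Y(\gamma^i,\gamma^j)$ by at most $2\norm{\eta^{-1}}$.
\end{proof}

\subsection{Commuting isometries}

Hyperbolicity enters the proof of Theorem \ref{formula} only through the following lemma.

\begin{lem}\label{commuting} Let $\alpha,\beta,f$ be isometries of a hyperbolic pseudo-metric space with basepoint $o$. Suppose that $\beta$ commutes with $\alpha$ and with $f$, and that $\beta$ is not elliptic. Then $d(\alpha^m o,f\alpha^m o)=O(\log m)$ as $m\to\infty$. This sequence is bounded unless $\alpha$ is parabolic.
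\end{lem}
\begin{proof} The injective hull of a $\delta$-hyperbolic metric space is geodesic and $\delta$-hyperbolic, and isometric actions extend to it \cite{La13}. So we may assume that the space is a geodesic metric space.

Suppose that $\alpha$ is not loxodromic, and set $D(m)=d(o,\alpha^m o)$. An isometry $h$ with $d(o,h^2o)>d(o,ho)+2\delta$ is loxodromic \cite[Chapter 9]{CDP90}, so $D(2m)\leq D(m)+2\delta$. Hence $D(m)\leq D(\lfloor m/2\rfloor)+2\delta+D(1)$, and $D(m)=O(\log m)$. If $\alpha$ is elliptic then $D$ is bounded. In both cases we conclude using $d(\alpha^m o,f\alpha^m o)\leq 2D(m)+d(o,fo)$.

Now suppose that $\alpha$ is loxodromic. The sets $\beta^j\langle\alpha\rangle o=\langle\alpha\rangle\beta^j o$ are quasi-geodesics with the same constants, each at finite Hausdorff distance from $\langle\alpha\rangle o$. By the Morse lemma there are a constant $R$ and integers $n_j$ with $d(\beta^jo,\alpha^{n_j}o)\leq R$ for all $j\in\Z$. The differences $n_{j+1}-n_j$ are bounded. So are the sums $n_j+n_{-j}$, because $d(\beta^{-j}o,\alpha^{-n_j}o)=d(\alpha^{n_j}o,\beta^jo)\leq R$. As $\beta$ is not elliptic, the $n_j$ are unbounded. Therefore they form a coarsely dense subset of $\Z$, and $\langle\alpha\rangle o$ lies in a bounded neighbourhood of $\langle\beta\rangle o$. Finally, $f$ moves every point of $\langle\beta\rangle o$ by exactly $d(o,fo)$.
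\end{proof}

\subsection{Examples}\label{examples}

If $\Gamma$ acts on a finite product of hyperbolic spaces, then an orbit map pulls the metrics of the factors back to a projection system. It is tame because it is finite.

On a mapping class group, let $d_Y(x,y)$ be the Hausdorff distance between the projections of $x$ and $y$ to the curve complex of a subsurface $Y$. This is a tame system with no parabolics which satisfies a distance formula \cite{MM00}. The same construction works for any hierarchically hyperbolic group (see Section \ref{conseq}).

Finally, let $d$ be a word metric on any finitely generated group. The invariant metrics $\log(1+2^{-k}d)$, $k\geq0$, are ultrametrics up to an additive error of $\log 2$, so they are uniformly hyperbolic. The case $k=0$ gives the action mentioned after Corollary \ref{products}. Taking $2^k$ copies of the $k$th metric, for every $k$, gives a projection system which satisfies a distance formula. So tameness cannot be omitted from Theorem \ref{formula}.

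\section{Construction of the automorphisms}\label{construction}

Fix $n\geq3$ and a basis $a,b,c,\dots$ of $F_n$. When we define an automorphism, the basis elements which are not mentioned are fixed. Automorphisms are composed as functions. We write $\abs{\phi}_{\Out}$ for the word length of the class of $\phi$ with respect to a fixed finite symmetric generating set of $\Out(F_n)$. Up to a constant factor, this is a lower bound for word length in any finitely generated subgroup of $\Aut(F_n)$ or $\Out(F_n)$.

\subsection{Twisting}

The reduced form of an element $p\in F_n\setminus\langle a\rangle$ begins with $a^jx$, where $j\in\Z$ and $x\neq a^{\pm1}$ is a letter. We call $(j,x)$ the \textbf{type} of $p$ and set $\lead(p)=j$. If $\phi\in\Aut(F_n)$ fixes $a$, define
\[
t_\phi(p)=\lead(\phi(p))-\lead(p).
\]

\begin{lem}\label{twist} There is a constant $C_0=C_0(n)$ with the following property. If $\phi\in\Aut(F_n)$ fixes $a$ and $p,q\in F_n\setminus\langle a\rangle$, then
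\[
\abs{t_\phi(p)-t_\phi(q)}\leq C_0\abs{\phi}_{\Out}.
\]
\end{lem}
\begin{proof} We work in the Cayley tree of $F_n$. Let $\zeta\neq\eta$ be boundary points and let $v\neq1$ have axis $\Ax(v)$ and translation length $\ell(v)$. Set
\[
\omega(\zeta,\eta,v)=\frac{\text{length}\big([\zeta,\eta]\cap\Ax(v)\big)}{\ell(v)},
\]
where the empty set has length $0$. Inner automorphisms preserve $\omega$.

Let $\psi$ be an automorphism. It is a bi-Lipschitz bijection of the vertex set. So there is some $R=R(\psi)$ such that $\psi$ maps the vertices of any line $[\zeta,\eta]$ into the $R$-neighbourhood of $[\psi\zeta,\psi\eta]$. Suppose that $\omega(\zeta,\eta,v)\geq k$ for an integer $k\geq1$. Then $[\zeta,\eta]\cap\Ax(v)$ contains vertices $x$ and $v^kx$. Their images $\psi(x)$ and $\psi(v)^k\psi(x)$ are at distance at least $k\,\ell(\psi v)$, and both lie within $R$ of each of the lines $[\psi\zeta,\psi\eta]$ and $\Ax(\psi v)$. The segment between the images therefore lies in both lines, apart from a subsegment of length $R$ at each end. Hence
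\[
\omega(\psi\zeta,\psi\eta,\psi v)\geq\omega(\zeta,\eta,v)-2R-1.
\]
Let $C_0$ be the maximum of $2R+1$ over representatives of the generators of $\Out(F_n)$. Writing $\phi^{-1}$ as a product of these and an inner automorphism, we get
\begin{equation}\label{omega}
\omega(\phi\zeta,\phi\eta,a)\leq\omega(\zeta,\eta,a)+C_0\abs{\phi}_{\Out}.
\end{equation}

Multiplying $q$ on the left or right by a power of $a$ does not change $t_\phi(q)$. So we may assume that $\lead(p)=\lead(q)$ and that $q\notin p\langle a\rangle$. Take $\zeta=pa^{\infty}$ and $\eta=qa^{\infty}$. Then $\omega(\zeta,\eta,a)=0$, while
\[
\omega(\phi\zeta,\phi\eta,a)=\abs{\lead(\phi(p))-\lead(\phi(q))}=\abs{t_\phi(p)-t_\phi(q)}.
\]
The lemma follows from (\ref{omega}).
\end{proof}

\subsection{Triangles}

Consider the six automorphisms
\[
\begin{array}{lll}
\tau: c\mapsto ca^{-1}, \qquad & v_1: c\mapsto bab^{-1}c, \qquad & v_3: b\mapsto bcac^{-1},\\[1mm]
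\sigma: b\mapsto a^{-1}b, & v_2: c\mapsto cb^{-1}ab, & v_4: b\mapsto c^{-1}acb.
\end{array}
\]
Evaluating on the basis shows that
\begin{equation}\label{triangle}
[v_1,\tau]=[v_2,\sigma]=[v_3,\sigma]=1\qquad\text{and}\qquad \tau^mv_4\tau^{-m}=\sigma^mv_4\sigma^{-m}\quad(m\in\Z).
\end{equation}
Indeed, both sides of the last equation send $b$ to $a^mc^{-1}aca^{-m}b$ and fix the other basis elements. For $m,N\geq1$ set
\[
w_{m,N}=(\tau^mv_4^N\tau^{-m})\,v_3^N\,v_2^N\,v_1^N.
\]
The next proposition says that each repetition of $w_{m,N}$ costs a definite multiple of $m$.

\begin{prop}\label{long} For all $k,m,N\geq1$ we have $\abs{w_{m,N}^{2k}}_{\Out}\geq 2km/C_0$.
\end{prop}
\begin{proof} We have $w_{m,N}=VU$, where
\[
U: c\mapsto (ba^Nb^{-1})\,c\,(b^{-1}a^Nb),\qquad V: b\mapsto (a^mc^{-1}a^Nca^{-m})\,b\,(ca^Nc^{-1}).
\]
The inverses of $U$ and $V$ are given by the same formulas with $-N$ in place of $N$.

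When $U^{\pm1}$ is applied to a reduced word, no letter $c^{\pm1}$ is cancelled. To see this, note that a non-trivial $c$-free word between consecutive letters $c$ and $c^{-1}$, in either order, is replaced by a conjugate of itself. For the same reason, $V^{\pm1}$ cancels no letter $b^{\pm1}$. So these automorphisms act on types as follows:
\[
\begin{array}{lll}
U^{\pm1}: & (j,c)\mapsto(j,b), & (j,c^{-1})\mapsto(j,b^{-1}),\\[1mm]
V^{\pm1}: & (j,b)\mapsto(j+m,c^{-1}),\quad & (j,b^{-1})\mapsto(j,c).
\end{array}
\]
Thus $(VU)^2$ takes elements of type $(j,c)$ to elements of type $(j+m,c)$. Its inverse $(U^{-1}V^{-1})^2$ takes elements of type $(j,b)$ to elements of type $(j+m,b)$.

Let $\phi=w_{m,N}^{2k}$. Then $t_\phi(c)=km$. The element $q=\phi^{-1}(b)$ has $\lead(q)=km$, so $t_\phi(q)=-km$. Now apply Lemma \ref{twist}.
\end{proof}

\subsection{Diagonals}

\begin{defn}\label{quintuple} A \textbf{diagonal quintuple} in a group is a tuple $(\alpha,\beta,f,g,u)$ such that $\langle\alpha,f\rangle$ commutes with $\langle\beta,g\rangle$, and $u$ commutes with $\alpha\beta$ and with $fg$. Its \textbf{test elements} are
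\[
\gamma_m=h_m^{-1}uh_m,\qquad\text{where } h_m=\alpha^{-m}f\alpha^m.
\]
\end{defn}

For each $N\geq1$, the $N$th powers of the entries of a diagonal quintuple again form a diagonal quintuple. We call it the $N$th power of the original.

\begin{prop}\label{diagonal} Every ample group $\Gamma$ contains a diagonal quintuple such that, for each of its powers, the test elements $\gamma_m$ have word length comparable to $m$.
\end{prop}
\begin{proof} For $w\in F_3$ let $\iota_w\in\Aut(F_3)$ be the map $x\mapsto wxw^{-1}$. For $y\in\langle a,b\rangle$ let $\kappa_y$ be the automorphism $c\mapsto y^{-1}cy$. Since $\kappa_y$ fixes $a$ and $b$, it commutes with $\iota_a$ and $\iota_b$. Since $\iota_y\kappa_y$ fixes $c$, it commutes with $\iota_c$. Hence $(\iota_a,\kappa_a,\iota_b,\kappa_b,\iota_c)$ is a diagonal quintuple in $E$. Some power of it lies in $\Gamma$.

Consider any $N$th power lying in $\Gamma$. Its test elements clearly have length $O(m)$ in $\Gamma$. They are $\gamma_m=\iota_w$, where
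\[
w=a^{-Nm}b^{-N}a^{Nm}\,c^N\,a^{-Nm}b^Na^{Nm}.
\]
For the lower bound we may assume that $n\geq4$, since the case $n=3$ follows by including $\Aut(F_3)$ in $\Aut(F_4)$. In $\Out(F_n)$ the class of $\gamma_m$ is represented by the automorphism $\phi$ which fixes $a,b,c$ and sends every other basis element $x$ to $w^{-1}xw$. For such an $x$ we have $t_\phi(x)=-Nm$, whereas $t_\phi(b)=0$. Lemma \ref{twist} gives $\abs{\gamma_m}_{\Out}\geq Nm/C_0$.
\end{proof}

\section{Orbits in coarse median spaces}\label{pfmedian}

We recall some facts about a median algebra $(M,\mu)$; see \cite{Bo13,Ro98}. The \emph{interval} $[p,q]$ is the set of $x$ with $\mu(p,x,q)=x$. A subset is \emph{convex} if it contains the interval between any two of its points, and is a \emph{halfspace} if both it and its complement are convex. A point lies in $[p,q]$ if and only if it lies in every halfspace containing $p$ and $q$. Two halfspaces \emph{cross} if each of them, and its complement, meets both the other and its complement. If $M$ has rank at most $\nu$, then no $\nu+1$ halfspaces pairwise cross. A \emph{median metric} for $\mu$ is a metric $\rho$ such that $x\in[p,q]$ if and only if $\rho(p,x)+\rho(x,q)=\rho(p,q)$.

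All we need to know about coarse median spaces is the following theorem of Bowditch; see \cite{Bo13} and \cite[Section 6]{Bo18}.

\begin{thm}\label{cone} Let $(M,d)$ be an asymptotic cone of a geodesic coarse median space of rank at most $\nu$. The ultralimit $\mu$ of the coarse median makes $M$ a median algebra of rank at most $\nu$, and $d$ is bi-Lipschitz equivalent to a median metric for $\mu$.
\end{thm}

The next lemma is a version of a familiar finiteness property of finite rank.

\begin{lem}\label{interval} Let $(M,d,\mu)$ be as in Theorem \ref{cone}, and let $g$ be an isometry of $(M,d)$ preserving $\mu$. If $g$ fixes $p$ and $q$, then $g^{\nu!}$ fixes $[p,q]$ pointwise.
\end{lem}
\begin{proof} Set $G=g^{\nu!}$. Let $H$ be a halfspace containing $q$ but not $p$. The halfspaces $H,gH,\dots,g^\nu H$ all contain $q$ and omit $p$. Two of them do not cross, and so one of those two contains the other. Thus $H$ and $g^jH$ are nested for some $1\leq j\leq\nu$. As $j$ divides $\nu!$, the sequence $(G^iH)_{i\in\Z}$ is monotone under inclusion.

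Let $x\in[p,q]$ and $x_i=G^ix\in[p,q]$. For each $H$ as above, the set of $i$ with $x_i\in H$ is closed either upwards or downwards in $\Z$. Any halfspace which separates two points of $[p,q]$ also separates $p$ from $q$. Therefore $x_j\in[x_i,x_k]$ whenever $i<j<k$.

Let $\rho$ be a median metric with $d\leq\Lambda\rho$ for some constant $\Lambda$. For every $k\geq1$,
\[
k\,d(x,Gx)=\sum_{i=0}^{k-1}d(x_i,x_{i+1})\leq\Lambda\sum_{i=0}^{k-1}\rho(x_i,x_{i+1})=\Lambda\rho(x_0,x_k)\leq\Lambda\rho(p,q).
\]
Hence $Gx=x$.
\end{proof}

\subsection*{Proof of Theorem \ref{median}}

Suppose that $\Gamma$ has an undistorted action on a geodesic coarse median space $X$ of rank at most $\nu$, preserving the median. Fix $o\in X$. There is some $L$ such that
\begin{equation}\label{qi}
d(o,\gamma o)\geq\abs{\gamma}_{\Out}/L-L\qquad\text{for all }\gamma\in\Gamma.
\end{equation}
We use the same names for the automorphisms of Section \ref{construction} and their classes in $\Out(F_n)$. Choose $e\geq1$ so that the $e$th powers of $\tau,\sigma,v_1,\dots,v_4$ lie in $\Gamma$, and set $N=e\cdot\nu!$.

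Let $M$ be an asymptotic cone of $X$ with basepoint $o$ and scaling factors $1,2,3,\dots$. Every sequence $(g_m)$ in $\Gamma$ with $\abs{g_m}=O(m)$ defines an isometry of $M$ which preserves $\mu$. Constant sequences fix $o$. Let $\hat\tau=(\tau^{em})_m$ and $\hat\sigma=(\sigma^{em})_m$, and consider the point
\[
x=\mu(o,\hat\tau o,\hat\sigma o)\in[o,\hat\tau o]\cap[o,\hat\sigma o]\cap[\hat\tau o,\hat\sigma o].
\]
By (\ref{triangle}):
\begin{itemize}
\item $v_1^e$ fixes $o$ and $\hat\tau o$,
\item $v_2^e$ and $v_3^e$ fix $o$ and $\hat\sigma o$,
\item $\hat\tau v_4^e\hat\tau^{-1}=\hat\sigma v_4^e\hat\sigma^{-1}$ fixes $\hat\tau o$ and $\hat\sigma o$.
\end{itemize}
By Lemma \ref{interval}, each of $v_1^N$, $v_2^N$, $v_3^N$ and $\hat\tau v_4^N\hat\tau^{-1}$ fixes $x$. Hence so does $\hat w=(w_{em,N})_m$. It follows that $d(o,\hat w^{2k}o)\leq2d(o,x)$ for every $k\geq1$.

On the other hand, Proposition \ref{long} and (\ref{qi}) give $d(o,\hat w^{2k}o)\geq 2ke/(C_0L)$. This is a contradiction for large $k$.

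For the last assertion of the theorem, consider a finite product of geodesic hyperbolic spaces. Taking centres of triangles in each factor gives a coarse median of finite rank \cite{Bo13}, which is preserved by all isometries permuting the factors. Hyperbolic factors which are not geodesic may first be replaced by their injective hulls. \qed

\section{Projections of the test elements}\label{pfformula}

Theorem \ref{formula} is a consequence of the following statement, which holds in any group.

\begin{prop}\label{short} Let $\Gamma$ be a group with a tame projection system and a diagonal quintuple. After replacing the quintuple by a suitable power, there are a finite set $\mathcal{F}\subseteq\bY$ and a constant $C$ with the following property. For each $m\geq2$ we have $d_Y(1,\gamma_m)\leq C\log m$ for all $Y$, and $d_Y(1,\gamma_m)\leq C$ for all $Y$ outside a translate of $\mathcal{F}$. If the system has no parabolics, then $\mathcal{F}$ may be taken to be empty.
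\end{prop}

By Lemma \ref{big}, the sets $B(\alpha)$, $B(\beta)$ and $B(\alpha\beta)$ are finite, and each is permuted by the centraliser of the corresponding element. These sets do not change when we pass to a power of the quintuple. So we may assume for the rest of this section that
\begin{equation}\label{fix}
\begin{array}{l}
\alpha,\beta,g \text{ fix } B(\alpha) \text{ pointwise},\\
\alpha,\beta,f \text{ fix } B(\beta) \text{ pointwise},\\
u \text{ fixes } B(\alpha\beta) \text{ pointwise}.
\end{array}
\end{equation}
Define finite sets
\[
\mcA_0=B(\alpha)\setminus B(\beta),\qquad \mcB_0=B(\beta)\setminus B(\alpha),\qquad \mcS=B(\alpha)\cap B(\beta),
\]
and put $\mcA=\mcA_0\cup f\mcA_0$ and $\mcB=\mcB_0\cup g\mcB_0$. Since $\beta$ and $g$ commute with $f$, they fix $\mcA\cup\mcS$ pointwise. Similarly, $\alpha$ and $f$ fix $\mcB\cup\mcS$ pointwise.

We write $z=\alpha^m\beta^m$. Below, ``bounded'' means bounded independently of $m$ and $Y$. The idea is that $u$ barely moves $z$ or $fgz$, and that in each $d_Y$ the point $fz$ is close to one of these two points.

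\begin{lem}\label{close} The distance $d_Y(z,fz)$ is bounded for $Y\notin\mcA\cup\mcS$, and $d_Y(fz,fgz)$ is bounded for $Y\notin\mcB\cup\mcS$. For $Y\in\mcS$ we have $d_Y(z,fz)=O(\log m)$, and this distance is bounded if the system has no parabolics.
\end{lem}
\begin{proof} Let $Y'=\beta^{-m}Y$. As $\beta$ commutes with $\alpha$ and $f$,
\[
d_Y(z,fz)=d_{Y'}(\alpha^m,f\alpha^m)\leq d_{Y'}(\alpha^m,1)+\norm{f}+d_{f^{-1}Y'}(1,\alpha^m).
\]
By Lemma \ref{big}, this is bounded as long as $Y'$ lies outside $B(\alpha)\cup fB(\alpha)=\mcA\cup\mcS$. That set is fixed pointwise by $\beta$, so it contains $Y'$ if and only if it contains $Y$. This proves the first claim.

By symmetry, $d_Y(z,gz)$ is bounded for $Y\notin\mcB\cup\mcS$. Now $d_Y(fz,fgz)=d_{f^{-1}Y}(z,gz)$ and $f$ preserves $\mcB\cup\mcS$, so the second claim follows.

If $Y\in\mcS$, then $\alpha,\beta,f$ act isometrically on $(\Gamma,d_Y)$, the isometry $\beta$ is not elliptic, and $d_Y(z,fz)=d_Y(\alpha^m,f\alpha^m)$. Since $\mcS$ is finite, the remaining claims follow from Lemma \ref{commuting}.
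\end{proof}

\begin{lem}\label{disjoint} The set $\mcA$ is fixed pointwise by $u$, and is disjoint from $\mcB\cup\mcS$.
\end{lem}
\begin{proof} Let $Y\in\mcA_0$. Since $\alpha$ fixes $Y$, the distance $d_Y(\alpha^m,\alpha^m\beta^m)=d_Y(1,\beta^m)$ is bounded over $m\in\Z$, whereas $\langle\alpha\rangle$ is $d_Y$-unbounded. So $Y\in B(\alpha\beta)$, and $u$ fixes $Y$ by (\ref{fix}). Moreover $fY=fgY$ and $u$ commutes with $fg$, so $u$ also fixes $fY$.

Now suppose that $Y$ lies in both $\mcA$ and $\mcB\cup\mcS$. Then $Y$ is fixed by both $f$ and $g$. Hence it lies in $\mcA_0$ and in $\mcB_0\cup\mcS=B(\beta)$, which is impossible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{short}] We have $zh_m=fz$. As $u$ commutes with $z$, also $fz\gamma_m=zuh_m=ufz$. Hence
\begin{equation}\label{translate}
d_Y(1,\gamma_m)=d_{fzY}(fz,ufz)\qquad\text{for all } Y,
\end{equation}
so it suffices to estimate the distances $d_Y(fz,ufz)$.

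Let $p$ be either $z$ or $fgz$. Then $up=pu$, so $d_Y(p,up)\leq\norm{u}$ by (\ref{right}). The triangle inequality gives
\begin{equation}\label{main}
d_Y(fz,ufz)\leq d_Y(fz,p)+\norm{u}+d_{u^{-1}Y}(p,fz).
\end{equation}

If $Y\in\mcA$, take $p=fgz$. By Lemma \ref{disjoint}, $u^{-1}Y=Y\notin\mcB\cup\mcS$. So the right hand side of (\ref{main}) is bounded by Lemma \ref{close}.

If $Y\notin\mcA$, take $p=z$. By Lemma \ref{disjoint}, $u^{-1}Y\notin\mcA$. So Lemma \ref{close} shows that the right hand side of (\ref{main}) is bounded unless $Y\in\mcS\cup u\mcS$. In that case it is $O(\log m)$, and is bounded if the system has no parabolics.

By (\ref{translate}), the proposition holds with $\mathcal{F}=\mcS\cup u\mcS$ in general, and with $\mathcal{F}=\emptyset$ if there are no parabolics.
\end{proof}

\subsection*{Proof of Theorem \ref{formula}}

Apply Proposition \ref{short} to the quintuple given by Proposition \ref{diagonal}. After increasing $C$, the resulting test elements satisfy the three listed conditions and the last assertion of the theorem. For every $K>C$ we then have
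\[
\sum_{Y\,:\,d_Y(1,\gamma_m)\geq K}d_Y(1,\gamma_m)\leq C^2\log m,
\]
while the word length of $\gamma_m$ is at least $m/C$. So there is no distance formula. \qed

\section{Consequences of Theorem \ref{formula}}\label{conseq}

\subsection{Proof of Corollary \ref{products}}

The factors of $X$ define a finite, and hence tame, projection system on $\Gamma$. Theorem \ref{formula} gives elements $\gamma_m$ with $\abs{\gamma_m}\geq m/C$ which move $o$ by $O(\log m)$ in every factor. This proves the first assertion.

A quasi-tree has no parabolic isometries \cite{Ma06}. So if all the factors are quasi-trees, then the infinite set $\set{\gamma_m}$ moves $o$ by a bounded amount, and the action is not metrically proper. \qed

\medskip
The second assertion holds, with the same proof, whenever no element acts parabolically on a factor which it preserves. For example, it holds when the stabiliser of each factor acts acylindrically on that factor.

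\subsection{Proof of Corollary \ref{hhg}}

Let $G$ be a hierarchically hyperbolic group with set of domains $\mathfrak{S}$. We use the following facts.
\begin{enumerate}
\item The projections $\pi_U$, $U\in\mathfrak{S}$, to the associated hyperbolic spaces are uniformly coarsely Lipschitz, and may be taken to be equivariant \cite{BHS19,DHS20}.
\item For each $C$, only finitely many $g\in G$ have $\pi_U(g)$ within distance $C$ of $\pi_U(1)$ for all $U$. This is the uniqueness axiom \cite{BHS19}.
\item Each cyclic subgroup $\langle g\rangle$ has unbounded projection to only finitely many domains, and has uniformly bounded projection to all the others \cite[Section 6]{DHS17}.
\item If $g$ fixes $U$ and $\pi_U(\langle g\rangle)$ is unbounded, then $g$ acts loxodromically on the hyperbolic space associated to $U$ \cite[Theorem 3.1]{DHS20}.
\end{enumerate}
Let $d_U(x,y)$ be the Hausdorff distance between $\pi_U(x)$ and $\pi_U(y)$. By (1), (3) and (4), these pseudo-metrics form a tame projection system with no parabolics on $G$, and hence on every subgroup of $G$.

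Suppose that an ample group $\Gamma$ is a subgroup of $G$. By Theorem \ref{formula}, there are infinitely many $\gamma\in\Gamma$ with $d_U(1,\gamma)\leq C$ for all $U$. This contradicts (2). \qed

\end{document}
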